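\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\herdisc}{herdisc}
\DeclareMathOperator{\detlb}{detlb}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\title{Discrepancy Minimization with Hereditary Guarantees\\ in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that, for every real $m\times n$ matrix $A$ of rank $r$, finds $x\in\{-1,1\}^n$ with $\|Ax\|_\infty=O(\sqrt{\log 2m\,\log 2r})\cdot\herdisc(A)$ in time $\tO(\nnz(A)+m+n)$. Larsen obtained the weaker factor $O(\log n\log^{3/2}m)$ in time $\tO(mn^2+n^3)$, and Deng, Li, Song and Weinstein obtained Larsen's factor in time $\tO(\nnz(A)+n^{2.53})$. Our bound also holds with the determinant lower bound in place of $\herdisc(A)$. In that form the factor is optimal up to a constant, and the running time is optimal up to logarithms. We further obtain the factor $O(\log(2\min\{m,n\}))$, the best known for polynomial-time algorithms, in time $\tO(mn)$. The main tool is a nearly linear time solver for sparse ridge regression with harmonically decaying singular values.
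\end{abstract}

\section{Introduction}

Let $A\in\R^{m\times n}$ be nonzero. Write $A_S$ for the submatrix with column set $S$, and $A_{I,J}$ for the submatrix with rows $I$ and columns $J$. Define
\[
\disc(A)=\min_{x\in\{-1,1\}^n}\|Ax\|_\infty,\qquad
\herdisc(A)=\max_{S}\disc(A_S),
\]
\[
\detlb(A)=\max_{|I|=|J|\ge1}|\det A_{I,J}|^{1/|I|}.
\]
Lov\'asz, Spencer and Vesztergombi~\cite{LSV} proved that
\begin{equation}\label{eq:lsv}
\detlb(A)\le 2\herdisc(A).
\end{equation}
We want to find quickly a coloring $x$ for which $\|Ax\|_\infty$ is at most a small multiple of $\herdisc(A)$.

Let $\nnz(A)$ be the number of nonzero entries of $A$, and let $N=\nnz(A)+m+n$ be the input size. The notation $\tO$ hides factors polylogarithmic in $N$. As in~\cite{Larsen}, we count operations on real numbers. Arithmetic, comparisons, square roots, and uniform or Gaussian samples have unit cost.

\subsection{Previous results}

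\begin{center}\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lll}
\hline
Source & Bound on $\|Ax\|_\infty$, up to a constant & Time\\
\hline
Bansal~\cite{Bansal} & $\log(mn)\cdot\herdisc(A)$ & polynomial (SDP)\\
Dadush et al.~\cite{DNTT} & $\log n\cdot\herdisc(A)$ & polynomial\\
Jiang, Reis~\cite{JR} & $\sqrt{\log m\log n}\cdot\detlb(A)$ & polynomial (SDP)\\
Larsen~\cite{Larsen} & $\log n\log^{3/2}m\cdot\herdisc(A)$ & $O(mn^2\log(2+m/n)+n^3)$\\
Deng et al.~\cite{DLSW} & $\log n\log^{3/2}m\cdot\herdisc(A)$ & $\tO(\nnz(A)+n^{2.53})$\\
\hline
Theorem~\ref{thm:main} & $\sqrt{\log 2m\,\log(2\rank A)}\cdot\detlb(A)$ & $\tO(\nnz(A)+m+n)$\\
Theorem~\ref{thm:dense} & $\log(2\min\{m,n\})\cdot\herdisc(A)$ & $\tO(mn)$\\
\hline
\end{tabular}
\end{center}

The exponent $2.53$ in~\cite{DLSW} relies on fast matrix multiplication and becomes $3$ without it. That paper also discusses implementations of the linear programming approach of Eldan and Singh~\cite{ES}. On square matrices all of these take at least matrix multiplication time.

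Nearly linear time algorithms are known for Spencer's theorem~\cite{JSS,JRT} and for Koml\'os-type bounds with a logarithmic loss~\cite{ALS,AdenAli}. Following the resolution of the Koml\'os conjecture, the constant bound can be attained in time $\tO(mn+n^\omega)$, where $\omega$ is the matrix multiplication exponent~\cite{AC}. These guarantees depend on the entries or the column norms of $A$, and they can exceed $\herdisc(A)$ by a polynomial factor. To our knowledge, no nearly linear time algorithm with a polylogarithmic hereditary guarantee was known, even for dense square matrices.

\subsection{New results}

Our algorithms round an arbitrary fractional point $y$. Discrepancy minimization is the case $y=0$.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given $A\in\R^{m\times n}$ of rank $r\ge1$ and $y\in[-1,1]^n$, runs in time $\tO(N)$ and outputs $x\in\{-1,1\}^n$ such that, with probability at least $1-1/N$,
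\[
\|A(x-y)\|_\infty=O\big(\sqrt{\log 2m\,\log 2r}\big)\cdot\detlb(A).
\]
By \eqref{eq:lsv}, the same bound holds with $\herdisc(A)$ in place of $\detlb(A)$. The algorithm is not given $r$ or $\detlb(A)$, and it does not use fast matrix multiplication.
\end{theorem}

Compared with~\cite{Larsen,DLSW}, this removes all polynomial overhead from the running time and improves the discrepancy bound by a factor of order at least $\log m\sqrt{\log n}$.

The factor in front of $\detlb(A)$ is optimal in the following sense. For fixed $\epsilon>0$ and all $n\le m\le2^{n^{1-\epsilon}}$, Li and Nikolov~\cite{LN} construct $m\times n$ matrices with $\herdisc=\Omega(\sqrt{\log m\log n})\cdot\detlb$. On the worst column submatrix of such a matrix, every coloring has discrepancy of this order.

When $m$ is superpolynomial in $n$, the factor $\log n$ of~\cite{DNTT} is smaller than $\sqrt{\log m\log n}$. We match it too, in time nearly linear in the dense input size.

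\begin{theorem}\label{thm:dense}
There is a randomized algorithm that, given $A\in\R^{m\times n}$ and $y\in[-1,1]^n$, runs in time $\tO(mn)$ and outputs $x\in\{-1,1\}^n$ such that, with probability at least $1-1/N$,
\[
\|A(x-y)\|_\infty=O\big(\log(2\min\{m,n\})\big)\cdot\herdisc(A).
\]
\end{theorem}

The main tool is a linear system solver. For a matrix $C$ with singular values $\sigma_j$, define the effective dimension
\[
d_C(\sigma)=\sum_j\frac{\sigma_j^2}{\sigma_j^2+\sigma^2}.
\]

\begin{theorem}\label{thm:solver}
Let $C\in\R^{p\times k}$ have at most $s\ge1$ nonzero entries in each column, and let $M=I+C^\top C$. Let $R\ge1$ and $\delta,\xi\in(0,1]$ be given, and put
\[
F=p+s(k+R),\qquad L=\log\frac{p+k+R}{\delta\xi}.
\]
In time $O(FL^8)$ a randomized algorithm either aborts or constructs a symmetric linear operator $Z$ that can be applied to a vector in time $O(FL^8)$. If
\begin{equation}\label{eq:decay}
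d_C(\sigma)\le R/\sigma\qquad\text{for all }\sigma\ge1,
\end{equation}
then with probability at least $1-\delta$ it does not abort and $M^{-1}\preceq Z\preceq(1+\xi)M^{-1}$.
\end{theorem}

For example, \eqref{eq:decay} holds whenever $R$ is at least half the nuclear norm of $C$.

We do not improve the best polynomial-time factor relative to $\herdisc(A)$. The contribution is to reach it in nearly linear time. We have not optimized logarithmic factors in the running time, and the proof of Theorem~\ref{thm:main} gives $O(N\log^{14}N)$.

\subsection{Method and credit}

Like Bansal's algorithm, ours is a random walk in the cube. It has $O(\log^2 2n)$ rounds. Suppose that $\detlb(A)\le1$. A step on a set of $k$ columns, forming a submatrix $B$, is a Gaussian vector with covariance roughly proportional to $(I+B^\top WB)^{-1}$. Here $W$ is a nonnegative diagonal matrix of trace $k$, chosen so that every row has small variance. This covariance replaces the orthogonal projections of~\cite{Larsen,DLSW}.

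A single determinant inequality (Lemma~\ref{lem:det}) shows both that the step makes progress and that $W^{1/2}B$ satisfies \eqref{eq:decay} with $R=2k$. Theorem~\ref{thm:solver} then samples the step in time $\tO(sk)$. We move only the sparser half of the available columns, which makes $sk$ at most the number of nonzero entries.

Several ingredients are adapted from earlier work.
\begin{itemize}
\item Cauchy--Binet estimates for the determinant lower bound appear in~\cite{Matousek,LarsenL2}.
\item The weights $W$ come from a regularized form of the John ellipsoid iteration of Cohen, Cousins, Lee and Yang~\cite{CCLY}.
\item Sampling by ridge leverage scores, and doing so along a decreasing chain of regularizers, follows~\cite{KLMMS,CMM}. Derezi\'nski and Sidford~\cite{DS} use recursive preconditioning to solve \emph{dense} systems with decaying spectra in nearly linear time.
\item In our sparse setting the recursion has no slack. Each level has half the size of the previous one and is called twice, so losing a constant factor per level would cost a polynomial factor overall. We avoid this loss with quadratic Chebyshev stabilization, an idea from the multilevel methods of Axelsson and Vassilevski~\cite{AV}.
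\end{itemize}

\section{Standard facts}

\begin{fact}[Matrix Chernoff bound, {\cite[Theorem 1.1]{Tropp}}]\label{f:chernoff}
Let $Y_j$ be finitely many independent positive semidefinite $p\times p$ matrices with $\sum_j\E Y_j=I$. Suppose that each $Y_j$ is deterministic or satisfies $\|Y_j\|\le1/\gamma$. Then for $0<u\le1$,
\[
\Pr\Big[\Big\|\sum_jY_j-I\Big\|>u\Big]\le2p\,e^{-u^2\gamma/3}.
\]
\end{fact}
Deterministic summands need no norm bound because they can be split into small pieces.

\begin{fact}[Chi-square tail bound]\label{f:chi}
The mean of the squares of $q$ independent centered Gaussians of variance $v$ lies in $[v/2,2v]$, except with probability at most $2e^{-q/16}$.
\end{fact}

\begin{fact}\label{f:square}
If $P\succ0$, $X$ is symmetric, and $aP^{-1}\preceq X\preceq bP^{-1}$ with $0<a\le b$, then $a^2P^{-1}\preceq XPX\preceq b^2P^{-1}$.
\end{fact}
Indeed, $P^{1/2}(XPX)P^{1/2}$ is the square of $P^{1/2}XP^{1/2}$, whose spectrum lies in $[a,b]$.

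All running time bounds below hold on every input, whether or not the hypotheses needed for correctness hold. A procedure that would divide by zero aborts.

\section{The solver: proof of Theorem~\ref{thm:solver}}

Let $c_1,\dots,c_k\in\R^p$ be the columns of $C$. Put
\[
K=\lceil\log_2(2R)\rceil,\qquad \eps=\frac1{8K},\qquad P_i=CC^\top+4^iI\quad(0\le i\le K).
\]
Then $1\le K=O(L)$ and $2R\le2^K<4R$. For the correctness analysis, assume \eqref{eq:decay}. If $\|C\|\ge1$, then $1/2\le d_C(\|C\|)\le R/\|C\|$. So in all cases $\|C\|\le2R\le2^K$.

For $i=K,K-1,\dots,0$ we construct a symmetric operator $X_i$ and a number $\kappa_i\ge1$ with
\begin{equation}\label{eq:inv}
\kappa_i^{-1}P_i^{-1}\preceq X_i\preceq P_i^{-1}.
\end{equation}
Since $4^KI\preceq P_K\preceq2\cdot4^KI$, we may start with $X_K=I/(2\cdot4^K)$ and $\kappa_K=2$.

\paragraph{Step 1: the recursion.}
Suppose that $X=X_{i+1}$ satisfies \eqref{eq:inv} at level $i+1$. From $P_i\preceq P_{i+1}\preceq4P_i$ we get
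\begin{equation}\label{eq:coarse}
(4\kappa_{i+1})^{-1}P_i^{-1}\preceq X\preceq P_i^{-1}.
\end{equation}
Step 2 will use $X$ to construct a matrix $H_i$ that is cheap to apply and satisfies
\begin{equation}\label{eq:H}
(1-\eps)P_i\preceq H_i\preceq P_i.
\end{equation}
Put $a=(1-\eps)/(4\kappa_{i+1})$ and define
\begin{equation}\label{eq:rec}
X_i=\frac{4(1-\eps)}{(1+a)^2}\big((1+a)X-XH_iX\big),
\qquad
\kappa_i=\frac{(1+a)^2}{4a(1-\eps)}.
\end{equation}

By \eqref{eq:coarse} and \eqref{eq:H}, we have $aH_i^{-1}\preceq X\preceq H_i^{-1}$. Hence the spectrum of $H_i^{1/2}XH_i^{1/2}$ lies in $[a,1]$. The polynomial
\[
f(u)=\frac{4u(1+a-u)}{(1+a)^2}
\]
maps $[a,1]$ into $[4a/(1+a)^2,\,1]$, and $H_i^{1/2}X_iH_i^{1/2}=(1-\eps)f(H_i^{1/2}XH_i^{1/2})$. Therefore
\[
\kappa_i^{-1}P_i^{-1}\preceq\kappa_i^{-1}H_i^{-1}\preceq X_i\preceq(1-\eps)H_i^{-1}\preceq P_i^{-1},
\]
which is \eqref{eq:inv} at level $i$.

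The numbers $\kappa_i$ are deterministic, and they grow almost additively:
\[
\kappa_i=\frac{(1+a)^2\kappa_{i+1}}{(1-\eps)^2}
\le\frac{\kappa_{i+1}+\frac12+\frac1{16\kappa_{i+1}}}{(1-\eps)^2}
\le\frac{\kappa_{i+1}+1}{(1-\eps)^2}.
\]
Since $(1-\eps)^{2K}\ge3/4$, it follows that for every $i$,
\begin{equation}\label{eq:kappa}
\kappa_i\le\tfrac43(K+2)\le4K.
\end{equation}

\paragraph{Step 2: constructing $H_i$.}
Let $\tau_j=c_j^\top P_i^{-1}c_j$. Then
\[
\sum_j\tau_j=\tr(CC^\top P_i^{-1})=d_C(2^i)\le R/2^i.
\]
Put $\beta=16K$. For independent standard Gaussian vectors $g\in\R^k$ and $g'\in\R^p$, the vector $z=X(Cg+2^ig')$ has covariance $XP_iX$. By \eqref{eq:coarse}, \eqref{eq:kappa} and Fact~\ref{f:square}, the variance of $c_j^\top z$ lies in $[\tau_j/\beta^2,\tau_j]$.

Draw $q$ independent copies of $z$, and let $\tilde\tau_j$ be $2\beta^2$ times the empirical mean of $(c_j^\top z)^2$. By Fact~\ref{f:chi}, except with probability $2ke^{-q/16}$,
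\[
\tau_j\le\tilde\tau_j\le4\beta^2\tau_j\qquad\text{for all }j.
\]
Condition on estimates with this property. For a parameter $\gamma$, include each $j$ in a set $J_i$ independently with probability $\pi_j=\min\{1,\gamma\tilde\tau_j\}$. Define
\[
H_i=\frac1{1+\eps/2}\Big(4^iI+\sum_{j\in J_i}\frac{c_jc_j^\top}{\pi_j}\Big),
\]
and store it in this factored form.

The expression in parentheses has expectation $P_i$. After conjugation by $P_i^{-1/2}$, each summand with $0<\pi_j<1$ has norm at most $\tau_j/\pi_j\le1/\gamma$, and all other summands are deterministic. Apply Fact~\ref{f:chernoff} with $u=\eps/2$. Since $(1-\eps/2)/(1+\eps/2)\ge1-\eps$, we obtain \eqref{eq:H} except with probability $2pe^{-\eps^2\gamma/12}$.

The expected size of $J_i$ is at most $\mu_i:=4\beta^2\gamma R/2^i$, and $\mu_i\ge\gamma$. We abort if $|J_i|>2\mu_i$. By the scalar Chernoff bound this has probability at most $e^{-\gamma/3}$.

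Choose $q=\Theta(L)$ and $\gamma=\Theta(\eps^{-2}L)$ with sufficiently large constants. Then the three failure probabilities sum to at most $\delta/K$, so all $K$ levels succeed with probability at least $1-\delta$. Whenever we have not aborted,
\begin{equation}\label{eq:size}
|J_i|=O(L^5R/2^i).
\end{equation}

\paragraph{Step 3: running time.}
We cannot afford to touch all $p$ coordinates in every recursive call. Let $U_i\subseteq[p]$ be the union of the supports of the columns indexed by $J_i\cup\dots\cup J_{K-1}$, and let $U_K=\emptyset$. Then $U_{i+1}\subseteq U_i$, and \eqref{eq:size} gives $|U_i|=O(sL^5R/2^i)$. Number the rows in the order in which they enter these sets, so that each $U_i$ is an initial segment.

The matrix $H_i$ is block diagonal with respect to $U_i$ and its complement, and on the complement it is a scalar multiple of the identity. By \eqref{eq:rec} and induction, the same holds for $X_i$. We compute and store these scalars.

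Let $t_i$ be the time needed to apply $X_i$ to a vector supported on $U_i$. To evaluate \eqref{eq:rec} on such a vector $v$, compute $u=X_{i+1}v$, then $H_iu$, then $X_{i+1}H_iu$. All these vectors are supported on $U_i$. Each application of $X_{i+1}$ consists of a recursive call on $U_{i+1}$ and a scalar multiplication on $U_i\setminus U_{i+1}$. Applying $H_i$ costs $O(1+|U_i|+s|J_i|)$. Thus
\[
t_i\le2t_{i+1}+O(sL^5R/2^i),\qquad t_K=O(1).
\]
Each level of the recursion contributes $O(sL^5R)$ in total, so $t_i=O(sL^6R)$ for all $i$.

It follows that $X_i$ can be applied to any vector in $\R^p$ in time $O(FL^6)$. Step 2 uses $O(L)$ such applications and $O(L)$ multiplications by $C$ and $C^\top$ per level. The whole construction therefore costs $O(FL^8)$.

\paragraph{Step 4: from $P_0$ to $M$.}
Let $\zeta=\xi/(1+4R^2)$ and $b=\lceil4K\ln(1/\zeta)\rceil=O(L^2)$. Define
\[
Y=\sum_{u=0}^{b-1}(I-X_0P_0)^uX_0,\qquad Z=I-C^\top YC.
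\]
Applying $Z$ costs $O(bFL^6)=O(FL^8)$.

The matrix $Q=P_0^{1/2}X_0P_0^{1/2}$ has spectrum in $[1/(4K),1]$, and $P_0^{1/2}YP_0^{1/2}=I-(I-Q)^b$. Hence $Y$ is symmetric and $(1-\zeta)P_0^{-1}\preceq Y\preceq P_0^{-1}$. The Woodbury identity gives $M^{-1}=I-C^\top P_0^{-1}C$. Since $\|M\|\le1+4R^2$, we conclude that
\[
0\preceq Z-M^{-1}=C^\top(P_0^{-1}-Y)C\preceq\zeta\,C^\top P_0^{-1}C\preceq\zeta I\preceq\xi M^{-1}.
\]
This proves Theorem~\ref{thm:solver}.\qed

\section{One Gaussian step}

Let $B\in\R^{p\times k}$ have rows $b_1^\top,\dots,b_p^\top$. Call $w\in\R_{\ge0}^p$ a \emph{weighting} if $\sum_iw_i=k$. For a weighting $w$, put
\[
C_w=\diag(w)^{1/2}B,\qquad M_w=I+C_w^\top C_w=I+\sum_iw_ib_ib_i^\top.
\]

\begin{lemma}\label{lem:det}
If $\detlb(B)\le1$, then for every weighting $w$ and every $\sigma>0$,
\[
\ln\det\big(I+\sigma^{-2}C_w^\top C_w\big)\le2k/\sigma.
\]
Consequently $d_{C_w}(\sigma)\le2k/\sigma$ and $\tr M_w^{-1}\ge k/e^2$.
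\end{lemma}

\begin{proof}
By the Cauchy--Binet formula, the principal minor of $C_w^\top C_w$ on a set $J$ of size $j$ equals
\[
\sum_{|I|=j}(\det B_{I,J})^2\prod_{i\in I}w_i\le\sum_{|I|=j}\prod_{i\in I}w_i\le\frac{k^j}{j!}.
\]
There are at most $k^j/j!$ such sets $J$. Expanding the determinant in principal minors gives
\[
\det\big(I+\sigma^{-2}C_w^\top C_w\big)
\le\sum_{j\ge0}\Big(\frac{(k/\sigma)^j}{j!}\Big)^2
\le\Big(\sum_{j\ge0}\frac{(k/\sigma)^j}{j!}\Big)^2=e^{2k/\sigma}.
\]
The bound on $d_{C_w}$ follows from $u/(1+u)\le\ln(1+u)$ for $u\ge0$. Finally, the AM--GM inequality and the case $\sigma=1$ give $\tr M_w^{-1}\ge k(\det M_w)^{-1/k}\ge k/e^2$.
\end{proof}

\begin{proposition}\label{prop:step}
Let $B\in\R^{p\times k}$ have at most $s\ge1$ nonzero entries in each column. Let $\delta\in(0,1/2]$ and $L=\log((p+k)/\delta)$. In time $O((p+sk)L^{10})$ a randomized algorithm either aborts, or constructs a sampler for a centered Gaussian distribution on $\R^k$ and draws one sample from it. If $\detlb(B)\le1$, then with probability at least $1-\delta$ the construction succeeds and the covariance $\Sigma$ satisfies
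\begin{equation}\label{eq:good}
\Sigma\preceq I,\qquad \tr\Sigma\ge\frac k{30},\qquad b_i^\top\Sigma b_i\le\frac{32\rank(B)}{k}\quad\text{for all }i.
\end{equation}
\end{proposition}

\begin{proof}
If $B=0$, take $\Sigma=I$. Otherwise delete the zero rows of $B$. Put $\rho=\rank(B)$ and $h_i(w)=b_i^\top M_w^{-1}b_i>0$.

\emph{A sampler for a fixed weighting.} By Lemma~\ref{lem:det}, Theorem~\ref{thm:solver} applies to $C_w$ with $R=2k$ and $\xi=1$. It gives an operator $Z$ with $M_w^{-1}\preceq Z\preceq2M_w^{-1}$. For independent standard Gaussian vectors $g\in\R^k$ and $g'\in\R^p$, the vector
\[
z=\tfrac12Z(g+C_w^\top g')
\]
has covariance $\Sigma_w=\frac14ZM_wZ$. By Fact~\ref{f:square},
\begin{equation}\label{eq:cov}
\tfrac14M_w^{-1}\preceq\Sigma_w\preceq M_w^{-1}.
\end{equation}
Hence $\Sigma_w\preceq I$, and Lemma~\ref{lem:det} gives $\tr\Sigma_w\ge k/(4e^2)\ge k/30$. Also $b_i^\top\Sigma_wb_i\le h_i(w)$. It remains to find a weighting with $h_i(w)\le32\rho/k$ for all $i$.

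Let $\tilde h_i$ be $8$ times the empirical mean of $(b_i^\top z)^2$ over $\Theta(L)$ samples. By \eqref{eq:cov} and Fact~\ref{f:chi}, with high probability
\begin{equation}\label{eq:est}
h_i(w)\le\tilde h_i\le16h_i(w)\qquad\text{for all }i.
\end{equation}

\emph{Choosing the weighting.} Let $T=\lceil\log_2(2p)\rceil$ and $w^{(0)}_i=k/p$. For $t=0,\dots,T-1$, compute estimates $\tilde h^{(t)}_i$ for $w^{(t)}$ and set
\[
w^{(t+1)}_i=\frac{k\,w^{(t)}_i\tilde h^{(t)}_i}{D_t},
\qquad D_t=\sum_iw^{(t)}_i\tilde h^{(t)}_i.
\]
Return the sampler for the average $\bar w=\frac1T\sum_{t<T}w^{(t)}$. There are $O(L)$ solver constructions and estimation steps. We give each a failure probability of order $\delta/L$, so that all succeed with probability at least $1-\delta$. Assume that they do.

For every weighting $w$ we have $\sum_iw_ih_i(w)=d_{C_w}(1)\le\rho$. So \eqref{eq:est} gives $D_t\le16\rho$. Since $w^{(T)}_i\le k$,
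\[
\prod_{t<T}\frac{k\,h_i(w^{(t)})}{16\rho}\le\frac{w^{(T)}_i}{w^{(0)}_i}\le p\le2^T.
\]
The function $1/h_i(w)=\min\{u^\top M_wu:b_i^\top u=1\}$ is a minimum of affine functions of $w$, so it is concave. By concavity and the AM--GM inequality,
\[
\frac1{h_i(\bar w)}\ge\frac1T\sum_{t<T}\frac1{h_i(w^{(t)})}
\ge\Big(\prod_{t<T}h_i(w^{(t)})\Big)^{-1/T}\ge\frac k{32\rho}.
\]
This proves \eqref{eq:good}. The algorithm constructs $O(L)$ solvers and applies each $O(L)$ times, which gives the stated running time.
\end{proof}

\section{The walk: proof of Theorem~\ref{thm:main}}

\subsection{Measuring progress}

For $y\in[-1,1]^n$, put $\Phi(y)=\sum_j\varphi(y_j)$, where $\varphi(u)=\sqrt{1-u^2}$. Note that
\begin{equation}\label{eq:phi}
1-|u|\le\varphi(u)\le\sqrt{2(1-|u|)}.
\end{equation}
Group the coordinates into \emph{classes} by their distance to the boundary:
\[
V_\ell(y)=\{j:\ 2^{-\ell-1}<1-|y_j|\le2^{-\ell}\},\qquad 0\le\ell\le\lceil2\log_2n\rceil.
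\]
A coordinate in $V_\ell$ contributes at most $\sqrt2\cdot2^{-\ell/2}$ to $\Phi$. A coordinate in no class contributes at most $1/n$, so these coordinates contribute at most $1$ in total.

\begin{lemma}\label{lem:pot}
Fix $y$ and $V=V_\ell(y)$. Let $v$ be a random vector supported on $V$ that has the same distribution as $-v$. Suppose that $\|v\|_\infty\le1$ always, and that $\E\|v\|_2^2\ge\theta|V|$. Then $y'=y+2^{-\ell-1}v$ lies in $[-1,1]^n$, and
\[
\E\sum_{j\in V}\varphi(y'_j)\le\Big(1-\frac\theta{60}\Big)\sum_{j\in V}\varphi(y_j).
\]
\end{lemma}

\begin{proof}
Let $j\in V$. Every $u$ within distance $2^{-\ell-1}$ of $y_j$ lies in $(-1,1)$ and satisfies $1-u^2\le2(1-|u|)\le3\cdot2^{-\ell}$. For such $u$,
\[
\varphi''(u)=-(1-u^2)^{-3/2}\le-(3\cdot2^{-\ell})^{-3/2}.
\]
Since $\E v_j=0$, Taylor's theorem gives
\[
\E\varphi(y'_j)\le\varphi(y_j)-\tfrac12\,4^{-\ell-1}(3\cdot2^{-\ell})^{-3/2}\,\E v_j^2
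\le\varphi(y_j)-\frac{2^{-\ell/2}}{42}\E v_j^2.
\]
Sum over $j\in V$. The claim follows from $\sum_{j\in V}\varphi(y_j)\le\sqrt2\cdot2^{-\ell/2}|V|$ and $42\sqrt2<60$.
\end{proof}

\subsection{The algorithm when $\detlb(A)\le1$}

Assume for now that $\detlb(A)\le1$. In particular, all entries of $A$ lie in $[-1,1]$. Put
\[
\eta=\big(2\lceil\log_2(30000\,n)\rceil\big)^{-1/2},\qquad c=\frac{\eta^2}{14400},\qquad n_t=(1-c)^tn.
\]
Let $T$ be the least nonnegative integer with $n_T\le1$. Then $T=O(\log^22n)$.

Start from $y^{(0)}=y$. In round $t=0,\dots,T-1$, compute the classes $V_\ell=V_\ell(y^{(t)})$. For every class with $|V_\ell|\ge n_t$, do the following with fresh randomness.
\begin{enumerate}
\item Let $S\subseteq V_\ell$ index the $k=\lceil|V_\ell|/2\rceil$ columns with the fewest nonzero entries. Let $B$ be $A_S$ with its zero rows deleted.
\item Draw $z\in\R^S$ by applying Proposition~\ref{prop:step} to $B$.
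\item Put $v=\eta z$ if $\|\eta z\|_\infty\le1$, and $v=0$ otherwise. Add $2^{-\ell-1}v$ to the coordinates in $S$.
\end{enumerate}
Call the resulting point $y^{(t+1)}$. It lies in $[-1,1]^n$ by the definition of the classes. After the last round, output a vertex $x\in\{-1,1\}^n$ nearest to $y^{(T)}$. If a subroutine aborts, output an arbitrary vertex.

There are $O(\log^32n)$ calls to Proposition~\ref{prop:step}. Choose its parameter $\delta=\Theta(\log^{-3}2n)$ so that the total failure probability is at most $1/10$.

\paragraph{Running time.}
Let $s$ be the largest number of nonzero entries in a column of $A_S$. At least $\lfloor|V_\ell|/2\rfloor+1\ge k$ columns in $V_\ell$ have $s$ or more nonzero entries. Hence $sk\le\nnz(A_{V_\ell})$. Also, $B$ has at most $sk$ rows. The class therefore costs $O((\nnz(A_{V_\ell})+|V_\ell|)\log^{10}N)$. The classes are disjoint, so a round costs $O(N\log^{10}N)$ and the walk costs $O(N\log^{12}N)$.

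\medskip
For the rest of the analysis, replace any failed construction by a Gaussian sampler that satisfies \eqref{eq:good}. Such a sampler exists by Proposition~\ref{prop:step}. The modified walk agrees with the real one with probability at least $9/10$.

\paragraph{Progress.}
Condition on the past and on the sampler for one class. Let $\mathcal E$ be the event $\|\eta z\|_\infty>1$. Since $\Sigma\preceq I$,
\[
\Pr[\mathcal E]\le2ne^{-1/(2\eta^2)}\le1/15000.
\]
By Cauchy--Schwarz, $\E[z_j^2\mathbf 1_{\mathcal E}]\le\sqrt{3\Pr[\mathcal E]}\le1/60$ for each $j$. Therefore
\[
\E\|v\|_2^2\ge\eta^2\Big(\frac k{30}-\frac k{60}\Big)\ge\frac{\eta^2}{120}|V_\ell|.
\]
The distribution of $v$ is symmetric. By Lemma~\ref{lem:pot}, every processed class loses in expectation at least a fraction $\eta^2/7200=2c$ of its potential.

For $t<T$ we have $n_t>1$. So the coordinates outside the processed classes have total potential at most
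\[
1+\sum_{\ell\ge0}\sqrt2\cdot2^{-\ell/2}n_t\le6n_t.
\]
Writing $\Phi_t=\Phi(y^{(t)})$, we obtain
\[
\E\Phi_{t+1}\le\E\Phi_t-2c\,(\E\Phi_t-6n_t)=(1-2c)\E\Phi_t+12cn_t.
\]
Since $\Phi_0\le n_0$, induction gives $\E\Phi_t\le12n_t$ for all $t\le T$. By Markov's inequality, $\Phi_T\le120$ with probability at least $9/10$. In that case \eqref{eq:phi} and the bound on the entries of $A$ give
\begin{equation}\label{eq:final}
\|A(x-y^{(T)})\|_\infty\le\|x-y^{(T)}\|_1\le\Phi_T\le120.
\end{equation}

\paragraph{Discrepancy.}
Fix a row $a^\top$ of $A$ and a number $u\in\R$. Again condition on the past and on the sampler for one class. Extend $z$ and $v$ by zeros to vectors in $\R^n$. Since $v$ is symmetric and $|a^\top v|\le\eta|a^\top z|$,
\[
\E e^{u\,a^\top v}=\E\cosh(u\,a^\top v)\le\E\cosh(u\eta\,a^\top z)
=\exp\big(u^2\eta^2\operatorname{Var}(a^\top z)/2\big).
\]
We have $\rank(B)\le\min\{k,r\}$ and $k\ge n_t/2$. So \eqref{eq:good} gives $\operatorname{Var}(a^\top z)\le64\min\{1,r/n_t\}$.

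The step in class $\ell$ is scaled by $2^{-\ell-1}$, and $\sum_{\ell\ge0}4^{-\ell-1}=1/3$. Applying the conditional bound successively to all classes and rounds, we get
\[
\E\exp\big(u\,a^\top(y^{(T)}-y)\big)\le e^{u^2\nu/2},
\qquad\text{where}\quad \nu=22\eta^2\sum_{t<T}\min\{1,r/n_t\}.
\]
The terms with $n_t>r$ form a geometric series with sum at most $1/c$. At most $1+(\ln r)/c$ indices $t$ satisfy $1<n_t\le r$. Hence
\[
\nu\le\frac{22\eta^2}{c}(2+\ln r)=O(\log2r).
\]
By the Chernoff bound and a union bound over the rows, with probability at least $9/10$,
\[
\|A(y^{(T)}-y)\|_\infty\le\sqrt{2\nu\ln(20m)}.
\]
Combine this with \eqref{eq:final}. With probability at least $7/10$, the real walk outputs $x$ with
\[
\|A(x-y)\|_\infty=O\big(\sqrt{\log2m\,\log2r}\big).
\]

\subsection{Removing the normalization}\label{sec:guess}

Let $\alpha=\max_{i,j}|A_{ij}|$. By Hadamard's inequality, $\alpha\le\detlb(A)\le\sqrt n\,\alpha$. For each
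\[
\lambda\in\{2^i\alpha:\ 0\le i\le\lceil\log_2n\rceil\},
\]
run the walk on $A/\lambda$ independently $O(\log N)$ times. Among all the outputs, return the one that minimizes $\|A(x-y)\|_\infty$.

One of these values of $\lambda$ satisfies $\detlb(A)\le\lambda\le2\detlb(A)$. With probability at least $1-1/N$, some run with this value achieves the bound $O(\lambda\sqrt{\log2m\,\log2r})$. The time bound for the walk holds for every $\lambda$, so the total time is $O(N\log^{14}N)$. This proves Theorem~\ref{thm:main}.\qed

\section{Very tall matrices: proof of Theorem~\ref{thm:dense}}

If $m\le n^2$, then $\log2m$ and $\log2r$ are both $O(\log(2\min\{m,n\}))$, and the result follows from Theorem~\ref{thm:main}. So assume $m>n^2$.

In this range we can afford linear programming. In the spirit of Eldan and Singh~\cite{ES}, we obtain each step by optimizing a random objective. We use the following result.

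\begin{fact}[van den Brand et al.\ {\cite[Theorem 1.2]{BLLSSSW}}]\label{f:l1}
Let $G\in\R^{p\times k}$ and $b\in\R^p$ have entries of absolute value at most $W$, and let $\delta>0$. In time $\tO((pk+k^{2.5})\log(W/\delta))$ one can compute, with high probability, a vector $z$ with $\|Gz+b\|_1\le\min_{z'}\|Gz'+b\|_1+\delta$.
\end{fact}

By repeating this algorithm and keeping the best answer, we may take its failure probability to be any inverse polynomial in $N$. As before, we analyze the process in which a failed call is replaced by a successful one.

We have $\alpha\le\herdisc(A)\le n\alpha$. By the guessing and repetition of Section~\ref{sec:guess}, it therefore suffices to assume $\herdisc(A)\le1$ and to achieve $\|A(x-y)\|_\infty=O(\log2n)$ with constant probability. For every guess, the entries of the scaled matrix lie in $[-1,1]$.

\begin{lemma}\label{lem:contract}
Suppose that $\herdisc(A)\le1$. Let $V\subseteq[n]$ have size $k$, and let
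\[
\mathcal X=\{\chi\in\{-1,0,1\}^V:\ \|A_V\chi\|_\infty\le1\}.
\]
If $g$ is uniform in $\{-1,1\}^V$, then $\E\max_{\chi\in\mathcal X}\langle g,\chi\rangle\ge k/2$.
\end{lemma}

\begin{proof}
Every subset of $V$ is the support of some $\chi\in\mathcal X$. Taking the subset $\{j:g_j=1\}$ shows that $\E\max_{\chi\in\mathcal X}\sum_jg_j|\chi_j|=k/2$.

Removing the absolute values does not decrease this expectation. This is the contraction principle~\cite[Theorem 4.12]{LT}, and we recall its proof. For any finite set of pairs $(u,t)\in\R^2$,
\[
\max(u+|t|)+\max(u-|t|)\le\max(u+t)+\max(u-t).
\]
Indeed, suppose the two maxima on the left are attained at $(u,t)$ and $(u',t')$. Their sum is at most $u+u'+|t-t'|$, which is at most the right side. Now remove the absolute values one coordinate at a time, applying this inequality with the other signs fixed.
\end{proof}

\paragraph{One step.}
Let $V$ be a class of size $k\ge1$. Draw $g\in\{-1,1\}^V$ uniformly. Put
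\[
\psi(u)=|u-1|+|u+1|-2=2\max\{|u|-1,0\},
\]
and define for $z\in\R^V$
\[
f(z)=\|z-g\|_1+k\sum_{j\in V}\psi(z_j)+k\sum_{i=1}^m\psi\big((A_Vz)_i\big).
\]
Up to an additive constant, $f$ is an $\ell_1$ regression objective with $2m+3k$ rows, $k$ columns, and entries bounded by $k$. By Fact~\ref{f:l1}, we find $z$ with $f(z)\le\min f+1/4$ in time $\tO(mn+n^{2.5})=\tO(mn)$.

Since $f(0)=k$, we have $f(z)\le2k$. Every $\psi$ term is therefore at most $2$, so $\|z\|_\infty\le2$ and $\|A_Vz\|_\infty\le2$.

Each $\chi\in\mathcal X$ has $f(\chi)=k-\langle g,\chi\rangle$. So Lemma~\ref{lem:contract} gives
\[
k-\E\|z\|_1\le\E\|z-g\|_1\le\E f(z)\le k/2+1/4.
\]
Hence $\E\|z\|_1\ge k/4$, and $\E\|z\|_2^2\ge(\E\|z\|_1)^2/k\ge k/16$.

Let $v=\pm z/2$, with an independent uniform sign. Then $v$ satisfies the hypotheses of Lemma~\ref{lem:pot} with $\theta=1/64$, and $\|A_Vv\|_\infty\le1$.

\paragraph{The walk.}
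In each round, compute such a vector $v$ for every nonempty class $V_\ell$, and add $2^{-\ell-1}v$ to the coordinates of that class. A round changes $Ay$ by at most $\sum_{\ell\ge0}2^{-\ell-1}=1$ in the maximum norm. The coordinates in no class contribute at most $1$ to the potential, so Lemma~\ref{lem:pot} gives
\[
\E\Phi_{t+1}-1\le\Big(1-\frac1{3840}\Big)(\E\Phi_t-1).
\]
After $T=\lceil3840\ln n\rceil$ rounds we have $\E\Phi_T\le2$, so $\Phi_T\le20$ with probability at least $9/10$. In that case, as in \eqref{eq:final}, a nearest vertex $x$ satisfies
\[
\|A(x-y)\|_\infty\le T+20=O(\log2n).
\]
The walk solves $O(\log^22n)$ regression problems, so it takes time $\tO(mn)$. This proves Theorem~\ref{thm:dense}.\qed

\end{document}
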